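\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\ep}{\varepsilon}
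\renewcommand{\d}{\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Multiplicative chaos and the M\"obius function beyond the conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Harper conjectured that the sums $\sum_{n\le x}\mu(n)\chi(n)$ and $\sum_{n\le x}\mu(n)n^{-it}$ exhibit, on average over the family, the better than squareroot cancellation of a random multiplicative function, even when $x$ is an arbitrary fixed power of the conductor. Earlier results in this range assume the Ratios Conjecture. We prove the conjectured bound for almost all lengths $x$, on a logarithmic scale, assuming only the Riemann hypothesis for the family. The saving is the one predicted by critical multiplicative chaos, uniformly in the order of the moment, and in the $t$-aspect our estimate is equivalent to the Riemann hypothesis. The method also gives a bound at every length. From it we deduce that, on the Riemann hypothesis, the M\"obius function cancels in every interval $[x,x+\sqrt x(\log x)^{0.154}]$.
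\end{abstract}

\maketitle

\section{Introduction}

Random multiplicative functions are studied largely for what they predict about arithmetic. One of their most striking predictions is that sums of multiplicative functions are typically smaller than the square root of their length, because the associated Euler products behave like critical multiplicative chaos. The probabilistic side of this phenomenon is now well understood \cite{Harper20,SW,GW,HKK}. On the arithmetic side, the prediction has been confirmed for character sums that are shorter than the conductor \cite{Harper23}. The applications that motivate the subject, however, need sums that are much longer than the conductor \cite{HarperICM}. This article is about those long sums.

We first describe the families that we average over. Section~\ref{sub:background} recalls the random model and Harper's conjecture, and Section~\ref{sub:results} contains our results.

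\subsection{Set-up}
Let $Q$ be large. We let $\chi$ be a completely multiplicative function drawn from one of the following two families.
\begin{enumerate}
\item[(D)] $Q=r$ is a prime, and $\chi$ is uniform among the $r-1$ Dirichlet characters modulo $r$.
\item[(Z)] $Q=T$, and $\chi(n)=n^{-it}$ with $t$ uniform in $[-T,T]$.
\end{enumerate}
We write $\bE$ and $\bP$ for the average and the probability over the family, and we call $Q$ the conductor. Put $L(s,\chi)=\sum_n\chi(n)n^{-s}$, so that $L(s,\chi)=\zeta(s+it)$ in Case (Z). By \emph{hypothesis} (RH) we mean the Riemann hypothesis for all the $L$-functions modulo $r$ in Case (D), including the principal one, and the Riemann hypothesis for $\zeta$ in Case (Z). Our main object is
\[
M(x,\chi)=\sum_{n\le x}\mu(n)\chi(n),
\]
where $\mu$ is the M\"obius function.

The model for $\chi$ is the Steinhaus random multiplicative function $\alpha$. It is completely multiplicative, and its values at the primes are independent and uniform on the unit circle. Expectation over $\alpha$ is written $\E$.

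\subsection{Background and motivation}\label{sub:background}

\subsubsection{The random model}
Harper \cite{Harper20} proved that, uniformly for $0\le q\le1$,
\begin{equation}\label{eq:harper}
\E\Big|\sum_{n\le x}\alpha(n)\Big|^{2q}\asymp\Big(\frac{x}{1+(1-q)\sqrt{\log\log x}}\Big)^q .
\end{equation}
In particular, the first moment is smaller than $\sqrt x$ by a factor $(\log\log x)^{1/4}$. The reason is that the sum is governed by the mean square of the random Euler product on the critical line, and this mean square approximates a critical multiplicative chaos. Saksman and Webb \cite{SW} constructed the limiting measure, and Gorodetsky and Wong \cite{GW} used it to find the limiting distribution of the sum. Hu, Kim and Kriechbaum \cite{HKK} treated a wide class of twists by a Gaussian coupling, and showed that the limit does not depend on how the prime cutoff is traded against the distance to the critical line.

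\subsubsection{The conductor}
Harper \cite{Harper23} transferred the upper bound in \eqref{eq:harper} to $M(x,\chi)$ for $x\le Q$, with $\log\log x$ replaced by $\log\log(10\min(x,Q/x))$. The saving disappears as $x$ approaches $Q$, where the orthogonality relations that make $\chi$ resemble $\alpha$ stop being available. He conjectured that this is a defect of the method: for every fixed $A$ and all $0\le q\le 1$, one should have
\begin{equation}\label{eq:conj}
\bE|M(x,\chi)|^{2q}\ll_A\Big(\frac{x}{1+(1-q)\sqrt{\log\log x}}\Big)^q\qquad\text{for }3\le x\le Q^A .
\end{equation}
The conjecture implies the Riemann hypothesis. Its case $x\approx Q^2$ would give cancellation of $\mu$ in intervals of length $o(\sqrt x)$, and so the M\"obius analogue of Legendre's conjecture. Harper's ICM survey \cite{HarperICM} singles out the problem of proving \eqref{eq:conj}, even on the generalised Riemann hypothesis.

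Wang and Xu \cite{WX} proved the Liouville version of \eqref{eq:conj} in Case (D), assuming (RH) together with a form of the Ratios Conjecture. Gou, Wang and Xu \cite{GWX} also approach short interval problems through hypotheses on ratios. Such hypotheses describe the fine vertical distribution of the zeros, and go far beyond (RH).

\subsection{Discussion of main results}\label{sub:results}
Our first theorem shows that no assumption on the vertical distribution of zeros is needed if a small proportion of lengths may be discarded.

\begin{maintheorem}\label{thm:main}
Fix $A\ge1$ and assume \textup{(RH)}. In both Case \textup{(D)} and Case \textup{(Z)}, uniformly for large $Q$ and $0\le q\le1$,
\begin{equation}\label{eq:main}
\bE\bigg(\frac1{\log Q}\int_1^{Q^A}\frac{|M(x,\chi)|^2}{x}\,\frac{\d x}{x}\bigg)^{q}\ll_A\Big(\frac1{1+(1-q)\sqrt{\log\log Q}}\Big)^q .
\end{equation}
Consequently, for each such $q$ and each $\eta\in(0,1)$ there is a set $\mathcal E$ with $\int_{\mathcal E}\d x/x\le\eta\log Q$ such that
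\begin{equation}\label{eq:ae}
\bE|M(x,\chi)|^{2q}\ll_A\frac1\eta\Big(\frac{x}{1+(1-q)\sqrt{\log\log x}}\Big)^q\qquad\text{for all }x\in[3,Q^A]\setminus\mathcal E .
\end{equation}
Conversely, if \eqref{eq:main} holds in Case \textup{(Z)} for one $q>0$ and every $A$, then the Riemann hypothesis is true.
\end{maintheorem}

Taking $q=1/2$ and $q=1$ in \eqref{eq:ae}, and using the orthogonality of characters, we obtain the following.

\begin{corollary}
Assume \textup{(RH)} in Case \textup{(D)}. For all $x\in[3,r^A]$ outside a set of logarithmic measure at most $\eta\log r$,
\[
\max_{(a,r)=1}\Big|\sum_{\substack{n\le x\\ n\equiv a\,(r)}}\mu(n)\Big|\ll_A\frac{\sqrt x}{\eta\,(\log\log x)^{1/4}}
\qquad\text{and}\qquad
\sum_{a=1}^{r-1}\Big|\sum_{\substack{n\le x\\ n\equiv a\,(r)}}\mu(n)\Big|^2\ll_A\frac x\eta .
\]
\end{corollary}

Thus (RH) by itself gives an error term below $\sqrt x$, simultaneously in all reduced residue classes, for almost all $x\le r^A$. It also gives the conjectured order of the variance for almost all such $x$.

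Without an exceptional set, we lose a small power of the logarithm.

\begin{maintheorem}\label{thm:every}
Fix $A\ge1$ and $w\in C_c^\infty(0,\infty)$, and assume \textup{(RH)}. In both cases, for every $1\le x\le Q^A$,
\[
\bE\Big|\sum_n\mu(n)\chi(n)w(n/x)\Big|\ll_{A,w}\sqrt x\,(\log Q)^{1/4}.
\]
\end{maintheorem}

In applications, part of this loss can be recovered. Let $\kappa=(1-\log2)/2=0.1534\ldots$

\begin{maintheorem}\label{thm:short}
Fix $\ep>0$. The following hold as $x\to\infty$.
\begin{enumerate}
\item[(i)] On the Riemann hypothesis, uniformly for $\sqrt x(\log x)^{\kappa+\ep}\le h\le x$,
\[
\sum_{x<n\le x+h}\mu(n)=o(h).
\]
\item[(ii)] Uniformly for primes $r\le\sqrt x(\log x)^{-\kappa-\ep}$ that satisfy \textup{(RH)}, and for $(a,r)=1$,
\[
\sum_{n\le x,\ n\equiv a\,(r)}\mu(n)=o(x/r).
\]
\end{enumerate}
\end{maintheorem}

The best earlier result on the Riemann hypothesis that we know of is due to Maier and Montgomery \cite{MM}. It requires $h\ge\sqrt x(\log x)^{C}$ for a certain constant $C$; see \cite[Section~1.3]{HarperICM}.

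\begin{remark}[What is not proved]
We do not prove \eqref{eq:conj} at every length. The set $\mathcal E$ might contain all $x\approx Q^2$, so Theorem~\ref{thm:main} does not give the analogue of Legendre's conjecture, and Theorem~\ref{thm:short} misses it by the factor $(\log x)^{\kappa+\ep}$. The situation resembles that of Montgomery's pair correlation function. Beyond the range of orthogonality, the Riemann hypothesis is known to bound that function on average \cite{GG}, but not pointwise.
\end{remark}

\begin{remark}[Relation to earlier methods]
Contours that bend away from the critical line where a prime sum is large were introduced by Maier and Montgomery \cite{MM} and developed by Soundararajan \cite{SoundMobius}. The decomposition of the primes into scales follows Soundararajan \cite{SoundMoments} and Harper \cite{Harper13}, with truncated exponentials as in Radziwi\l\l\ and Soundararajan \cite{RS}. Conditioning on sampled values of a short prime sum is the idea of Harper \cite{Harper23}. Separating integers by their number of prime factors is classical, and was used in this circle of problems by Bondarenko and Seip \cite{BS}.

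What we add is a Plancherel inequality along a bent contour that loses only a constant, and a majorant for $1/|L|^2$ on that contour which decouples from the small primes. Together these make the random Euler product available at lengths where orthogonality is not. The one result on multiplicative chaos that we use as an input is the estimate \eqref{eq:harperchaos} of Harper.
\end{remark}

\subsection{Notation and conventions}
The letter $p$ denotes a prime, and $\omega(n)$ is the number of distinct prime factors of $n$. We always assume that $Q$ is large. Implied constants may depend on the fixed data $A$, $w$, $\ep$ and on the parameter $b$ below, but never on $q$.

A \emph{polynomial of length $\le N$} is an expression $R=\sum_{n\le N}a_n\chi(n)$ with coefficients that do not depend on $\chi$. We put $\|R\|^2=\sum|a_n|^2$. Under the sign $\E$, the function $\chi$ is always replaced by $\alpha$, so that $\|R\|^2=\E|R|^2$.

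We call $\chi$ \emph{regular} if $\chi^2$ is non-principal in Case (D), and if $|t|\ge2\sqrt T$ in Case (Z). The other members of the family have probability $O(Q^{-1/2})$. For regular $\chi$, hypothesis (RH) makes $\log L(s,\chi)$ holomorphic in $\{\Re s>1/2,\ |\Im s|\le\sqrt Q\}$, and we define complex powers of $L$ through this logarithm.

\section{The proofs of Theorems~\ref{thm:main} and~\ref{thm:every}}\label{sec:proof}

This section describes the strategy, states four inputs, and deduces the first two theorems from them. The standard facts that we use are collected in Section~\ref{sec:prelim}.

By Plancherel's identity, the integral in \eqref{eq:main} is controlled by the mean square of $1/L(s,\chi)$ on a line at distance about $1/\log Q$ from the critical line. Sharp negative moments so close to the critical line are not known on (RH); see \cite{BF}. The difficulty can be seen heuristically. A cluster of $m$ zeros can make $1/|L|^2$ as large as $m^{2m}$, and moments of prime sums only show that such clusters have frequency at most about $m^{-m}$. However, we only need $x\le Q^A$. Passing the cluster at distance $m/\log Q$ therefore costs just a factor $e^{O(Am)}$, which the rarity of the cluster easily absorbs.

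We detect such places by prime sums. Let $V_0$ be a large absolute constant that is a multiple of $20$, and set
\[
V_j=2^jV_0,\qquad X_j=Q^{1/V_j},\qquad \ell_j=\frac1{\log X_j}=\frac{V_j}{\log Q}.
\]
Let $K$ be the least index with $X_K\le\log Q$. Then $X_K>\sqrt{\log Q}$ and $V_K\asymp\log Q/\log\log Q$. Split the primes up to $X_0$ into the \emph{scales}
\[
B_j=\{p:X_{j+1}<p\le X_j\}\quad(0\le j<K),\qquad B_K=\{p:p\le X_K\}.
\]
By Mertens' theorem, $\sum_{p\in B_j}1/p\le1$ for $j<K$, and $\sum_{p\in B_K}1/p\ll\log\log\log Q$. For complex $\delta$ and real $u$, define
\[
D_j(\delta)=\sum_{p\in B_j}\frac{\chi(p)}{p^{1/2+\delta}},\qquad
P_j(u)=-D_j(iu)-\frac12\sum_{p\in B_j}\frac{\chi(p)^2}{p^{1+2iu}},\qquad
S_k(u)=\sum_{j=k}^KP_j(u).
\]
Thus $\exp S_k(u)$ is, up to a bounded factor, the Euler product for $1/L(\frac12+iu,\chi)$ cut off at $X_k$.

We say that scale $j$ is \emph{good at $u$} if $|D_j(\delta)|\le V_j^{3/4}$ throughout the disc $|\delta-iu|\le10\ell_j$. In that case
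\begin{equation}\label{eq:Pgood}
|P_j(u)|\le2V_j^{3/4}.
\end{equation}
Scale $K$ is always good, because $D_K\ll\sqrt{\log Q}$ on its disc. Let $k(u)$ be the least $k\ge0$ such that the scales $k,\dots,K$ are all good at $u$. For complex $z$ and $b\ge0$, put
\[
W_{z,b}(u)=\exp\big(\Re\,(zS_{k(u)}(u))+bV_{k(u)}\big).
\]
Finally, let $\cU=\ell_0\Z$, and let $U$ be the largest element of $\cU$ that does not exceed $\sqrt Q$.

The first input, proved in Section~\ref{sec:contour}, provides a contour on which $W_{z,b}$ majorises $|L|^{-z}$, with room for the growth of $x^s$.

\begin{proposition}\label{prop:contour}
Assume \textup{(RH)} and fix $A\ge1$. There is a constant $b=b(A)$ with the following property. For each regular $\chi$ there is a simple path $\Gamma$ in the rectangle $2\ell_0\le\Re\delta\le2\ell_K$, $|\Im\delta|\le U$, which is made of edges of the lattice $\ell_0\Z[i]$ and runs from the bottom side to the top side, such that for $|z|\le2$,
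\begin{equation}\label{eq:contour}
\int_\Gamma\big|L(\tfrac12+\delta,\chi)^{-z}\big|\,\frac{Q^{4A\Re\delta}}{1+(\Im\delta)^2}\,|\d\delta|\ll\ell_0\sum_{u\in\cU}\frac{W_{z,b}(u)}{1+u^2}.
\end{equation}
Moreover, $\log L(\frac12+\delta,\chi)\ll\log Q/\log\log Q$ on the two horizontal half-lines that go to the right from the endpoints of $\Gamma$.
\end{proposition}

The other inputs are unconditional. In Section~\ref{sec:mean} we show that the majorant has the mean value predicted by the model.

\begin{proposition}\label{prop:mean}
Fix $b\ge0$. Uniformly for $|z|\le4$, $u\in\R$ and $0\le k\le K$,
\[
\bE\big[W_{z,b}(u)\one_{k(u)=k}\big]\ll e^{-V_k}(\log Q)^{|z|^2/4}.
\]
In particular, $\bE W_{z,b}(u)\ll(\log Q)^{|z|^2/4}$.
\end{proposition}

For $z=2$, this mean value comes from rare members of the family, and the low moments of an average over $u$ are smaller.

\begin{proposition}\label{prop:low}
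Fix $b\ge0$, and let $I_n=\ell_0\sum_{u\in\cU\cap[n,n+1)}W_{2,b}(u)$. Uniformly for $n\in\Z$ and $2/3\le q\le1$,
\[
\bE I_n^q\ll\Big(\frac{\log Q}{1+(1-q)\sqrt{\log\log Q}}\Big)^q .
\]
\end{proposition}

In Section~\ref{sec:low} we reduce Proposition~\ref{prop:low} to the following estimate for critical chaos. Appendix~\ref{sec:app} derives it from a result of Harper.

\begin{proposition}\label{prop:chaos}
Uniformly for large $y$ and $2/3\le q\le1$,
\[
\E\bigg(\int_0^1\prod_{p\le y}\Big|1-\frac{\alpha(p)}{p^{1/2+iu}}\Big|^2\d u\bigg)^q\ll\Big(\frac{\log y}{1+(1-q)\sqrt{\log\log y}}\Big)^q .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $Y=A\log Q$ and $\fm(v)=e^{-v/2}M(e^v,\chi)$. The integral in \eqref{eq:main} equals $\cI=\int_0^Y|\fm(v)|^2\d v$. By \eqref{eq:littlewood}, we always have $\cI\ll Q^{1/4}$. The irregular $\chi$ therefore contribute $O(1)$ to $\bE\cI^q$.

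Let $\chi$ be regular. By \eqref{eq:littlewood}, for $\Re\delta>0$ we have the absolutely convergent representation
\[
f(\delta):=\frac1{(\frac12+\delta)L(\frac12+\delta,\chi)}=\int_0^\infty\fm(v)e^{-\delta v}\,\d v .
\]
Take $\phi\in L^2(0,Y)$ of norm one, and let $\Phi(\delta)=\int_0^Y\phi(v)e^{\delta v}\d v$. This function is entire. For $\sigma\ge0$ it satisfies
\begin{equation}\label{eq:Phi}
|\Phi(\sigma+iu)|\le\sqrt Ye^{Y\sigma},\qquad\int_\R|\Phi(\sigma+iu)|^2\d u\le2\pi e^{2Y\sigma}.
\end{equation}
Let $c=1/(100A)$, which exceeds $2\ell_K$. Parseval's identity gives
\[
\int_0^Y\fm(v)\phi(v)\,\d v=\frac1{2\pi i}\int_{\Re\delta=c}f(\delta)\Phi(\delta)\,\d\delta .
\]
Replace the part $|\Im\delta|\le U$ of the line by $\Gamma$ and two horizontal segments. On those segments $f\ll Q^{-1/2+o(1)}$, by the last assertion of Proposition~\ref{prop:contour}. On the rest of the line, $f(c+iu)\ll(Q|u|)^{1/100}/|u|$ by \eqref{eq:littlewood}. Since $e^{Yc}=Q^{1/100}$, the bounds \eqref{eq:Phi} and Cauchy--Schwarz show that these parts contribute $O(1)$.

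On $\Gamma$ we use the entire function $\Theta(\delta)=\Phi(\delta)e^{-2Y\delta}$. By \eqref{eq:Phi}, the area integral of $|\Theta|^2$ over $\Re\delta>0$ is at most $\pi/Y$. For $\delta\in\Gamma$, the value $|\Theta(\delta)|^2$ is at most the mean of $|\Theta|^2$ over the disc of radius $\ell_0$ about $\delta$, and this disc lies in the right half-plane. Because $\Gamma$ is a simple lattice path, any disc of radius $\ell_0$ contains a length $O(\ell_0)$ of it. Hence
\[
\int_\Gamma|\Theta(\delta)|^2|\d\delta|\ll\frac1{\ell_0Y}\le1 .
\]
By Cauchy--Schwarz and \eqref{eq:contour} with $z=2$,
\[
\Big|\int_\Gamma f\Phi\,\d\delta\Big|^2\ll\int_\Gamma|f(\delta)|^2Q^{4A\Re\delta}|\d\delta|\ll\sum_{n\in\Z}\frac{I_n}{1+n^2}.
\]
Taking the supremum over $\phi$, we find that $\cI\ll1+\sum_nI_n/(1+n^2)$.

For $2/3\le q\le1$, the function $x\mapsto x^q$ is subadditive and $\sum_n(1+n^2)^{-q}\ll1$. So \eqref{eq:main} follows from Proposition~\ref{prop:low}. For $q<2/3$ it follows from the case $q=2/3$ by H\"older's inequality.

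By Jensen's inequality, $Y^{-1}\int_0^Y\bE|\fm(v)|^{2q}\d v\le\bE(\cI/Y)^q$. Markov's inequality in the variable $v$ now gives \eqref{eq:ae}, because $\log\log x\le\log\log Q+\log A$.

For the converse, suppose that \eqref{eq:main} holds in Case (Z) for some $q>0$. Then $\cI\ll_A\log T$ for at least one $t\in[-T,T]$. Write $M(x)=\sum_{n\le x}\mu(n)$. For this $t$, partial summation gives
\[
e^{-v/2}|M(e^v)|\le|\fm(v)|+T\int_0^v|\fm(v')|\,e^{-(v-v')/2}\,\d v'.
\]
By Young's inequality, $\int_1^{T^A}|M(x)|^2x^{-2}\d x\ll_AT^3$. Since $A$ is arbitrary, $\int_1^X|M(x)|^2x^{-2}\d x\ll_\eta X^\eta$ for every $\eta>0$. Thus $\int_1^\infty M(x)x^{-s-1}\d x$, which equals $1/(s\zeta(s))$ for $\Re s>1$, is holomorphic for $\Re s>1/2$.
\end{proof}

We prove Theorem~\ref{thm:every} with an extra twist, which is needed in Section~\ref{sec:short}. For $|z|\le2$, let
\[
M_z(x,\chi)=\sum_n\mu(n)z^{\omega(n)}\chi(n)w(n/x).
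\]
The associated Dirichlet series is $F_z(s,\chi)=\prod_p(1-z\chi(p)p^{-s})$. Comparing Euler factors up to second order, we find
\begin{equation}\label{eq:Fz}
F_z(s,\chi)=L(s,\chi)^{-z}L(2s,\chi^2)^{(z-z^2)/2}H_z(s,\chi),
\end{equation}
where $H_z$ is holomorphic and uniformly bounded for $\Re s\ge1/2$. The Mellin transform $\tilde w$ decays faster than any power in vertical strips, and
\begin{equation}\label{eq:mellin}
M_z(x,\chi)=\frac1{2\pi i}\int_{\Re s=2}F_z(s,\chi)x^s\tilde w(s)\,\d s .
\end{equation}

\begin{lemma}\label{lem:twist}
Assume \textup{(RH)}. Uniformly for $1\le x\le Q^A$ and $|z|\le2$,
\[
\bE\big[|M_z(x,\chi)|\one_{\chi\text{ regular}}\big]\ll\sqrt x\,(\log Q)^{|z|^2/4}(\log\log Q)^{|z-z^2|/2}.
\]
\end{lemma}

\begin{proof}
Move the part $|\Im s|\le U$ of the line in \eqref{eq:mellin} to $\frac12+\Gamma$. On the horizontal segments and on the rest of the line we have $F_z\ll Q$ and $|x^s|\le Q^{2A}$. These parts contribute $O(1)$, by the decay of $\tilde w$. For $\delta\in\Gamma$ we have $|x^{1/2+\delta}|\le\sqrt x\,Q^{A\Re\delta}$. So \eqref{eq:Fz}, \eqref{eq:oneline} and \eqref{eq:contour} give
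\[
M_z(x,\chi)\ll1+\sqrt x\,(\log\log Q)^{|z-z^2|/2}\,\ell_0\sum_{u\in\cU}\frac{W_{z,b}(u)}{1+u^2}.
\]
Now apply Proposition~\ref{prop:mean}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:every}]
Take $z=1$ in Lemma~\ref{lem:twist}. By \eqref{eq:littlewood} and partial summation, the irregular $\chi$ contribute $O(\sqrt x\,Q^{-1/4})$.
\end{proof}

\section{Preliminaries: mean values and the Riemann hypothesis}\label{sec:prelim}

\subsection{Short polynomials}

\begin{lemma}\label{lem:orth}
If $R$ and $R'$ have length $\le Q^{1/5}$, then $\bE[R\overline{R'}]=\E[R\overline{R'}]+O(Q^{-1/2}\|R\|\|R'\|)$. In particular, $\bE|R|^2\le2\|R\|^2$.
\end{lemma}

\begin{proof}
In Case (D) there is no error term. In Case (Z), for distinct $m,n\le Q^{1/5}$ we have $|\bE\chi(m)\overline{\chi(n)}|\le(T|\log(m/n)|)^{-1}\ll Q^{-4/5}$. The sum of the absolute values of the coefficients of $R$ is at most $Q^{1/10}\|R\|$, and similarly for $R'$.
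\end{proof}

\begin{lemma}\label{lem:moments}
Let $D=\sum_p(c_p\chi(p)+c_p'\chi(p)^2)$ be a finite sum, and put $\varsigma^2=\sum_p(|c_p|^2+|c_p'|^2)$. Then $\|D^m\|\le(\varsigma\sqrt{2m})^m$ for all integers $m\ge1$.
\end{lemma}

\begin{proof}
Expanding the power gives $\E|\sum_pc_p\alpha(p)|^{2m}\le m!\,(\sum_p|c_p|^2)^m$. The same holds with $\alpha(p)^2$ in place of $\alpha(p)$, since these variables are also independent and uniform. Combine the two bounds by Minkowski's inequality.
\end{proof}

\subsection{Consequences of the Riemann hypothesis}
Assume (RH), and fix $\eta>0$. We use the following classical bounds, which go back to Littlewood; see \cite[Chapter~XIV]{Titchmarsh}, \cite[Section~13.2]{MV} and \cite[Section~5.7]{IK}. For every $\chi$ in the family and $\Re s\ge\frac12+\eta$,
\begin{equation}\label{eq:littlewood}
1/L(s,\chi)\ll_\eta\big(Q(1+|\Im s|)\big)^\eta,\qquad M(x,\chi)\ll_\eta x^{1/2+\eta}Q^\eta .
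\end{equation}
In the same half-plane, for non-principal $\chi$ modulo $r$,
\begin{equation}\label{eq:lindelof}
\log L(s,\chi)=o\big(\log(r(2+|\Im s|))\big),\qquad\log\zeta(s)=o(\log|\Im s|),
\end{equation}
as $r(2+|\Im s|)\to\infty$ and $|\Im s|\to\infty$ respectively. For regular $\chi$,
\begin{equation}\label{eq:oneline}
|\log L(s,\chi^2)|\le\log\log\log Q+O(1)\qquad(\Re s\ge1,\ |\Im s|\le2\sqrt Q).
\end{equation}

We also need Selberg's approximation to $\log L$; see \cite[Sections~14.20--14.21]{Titchmarsh}. We recall its proof, so as to cover both families. Let $\Lambda_X(n)=\Lambda(n)\min(1,2-\log n/\log X)$ for $n\le X^2$, where $\Lambda$ is the von Mangoldt function.

\begin{lemma}\label{lem:selberg}
Assume \textup{(RH)}. Let $\chi$ be regular, $4\le X\le Q$, $|u|\le\sqrt Q$ and $\sigma\ge\sigma_1:=1/\log X$. Then, with $s=\frac12+\sigma+iu$,
\[
\log L(s,\chi)=\sum_{2\le n\le X^2}\frac{\Lambda_X(n)\chi(n)}{n^s\log n}+O\Big(\frac{|\Delta|+\log Q}{\log X}\Big),\qquad
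\Delta=\sum_{n\le X^2}\frac{\Lambda_X(n)\chi(n)}{n^{1/2+\sigma_1+iu}}.
\]
\end{lemma}

\begin{proof}
Selberg's explicit formula states that
\[
\frac{L'}L(s,\chi)=-\sum_{n\le X^2}\frac{\Lambda_X(n)\chi(n)}{n^s}+\frac1{\log X}\sum_\rho\frac{X^{\rho-s}-X^{2(\rho-s)}}{(s-\rho)^2}+O(X^{-\sigma}).
\]
Here $\rho=\frac12+i\gamma$ runs over the non-trivial zeros of $L(\cdot,\chi)$. The error term comes from the trivial zeros and, in Case (Z), from the pole, which is at distance at least $\sqrt Q$ from $s$. The second term on the right has modulus at most $(1+e^{-1})X^{-\sigma}\Sigma$, where
\[
\Sigma=\sum_\rho\frac{\sigma_1}{\sigma_1^2+(u-\gamma)^2}=\Re\frac{L'}L(\tfrac12+\sigma_1+iu,\chi)+O(\log Q)
\]
by the Hadamard factorisation. Take $\sigma=\sigma_1$. As $e^{-1}(1+e^{-1})<1$, we get $\Sigma\ll|\Delta|+\log Q$. Insert this bound in the explicit formula, and integrate from $\sigma$ to $\infty$.
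\end{proof}

\section{A contour adapted to the primes: proof of Proposition~\ref{prop:contour}}\label{sec:contour}

We first show that the good scales determine $\log L$ at the matching distance from the critical line.

\begin{lemma}\label{lem:local}
Assume \textup{(RH)}. Let $\chi$ be regular, $u\in\R$ and $k(u)\le k\le K$. If $\Re\delta\ge2\ell_k$, $|\delta-iu|\le5\ell_k$ and $|\Im\delta|\le\sqrt Q$, then
\[
-\log L(\tfrac12+\delta,\chi)=S_k(u)+O(V_k).
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:selberg} with $X=\sqrt{X_k}$, so that $\sigma_1=2\ell_k$ and $\log Q/\log X=2V_k$. The sum $\Delta$ is evaluated at $\delta_1=2\ell_k+i\Im\delta$, which also lies within $5\ell_k$ of $iu$. If $k=K$, then the main sum, $\Delta/\log X$ and $S_K(u)$ are all trivially $O(\sqrt{X_K})=O(V_K)$. So assume that $k<K$.

The proper prime powers contribute $O(1)$ to $\Delta/\log X$, and the cubes and higher powers contribute $O(1)$ to the main sum. We have $p^{-2\delta}=p^{-2iu}+O(\ell_k\log p)$ for $p\le X_k$, and $\sum_{\sqrt X<p\le X_k}1/p\ll1$. Hence the squares contribute $\frac12\sum_{p\le X_k}\chi(p)^2p^{-1-2iu}+O(1)$ to the main sum.

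It remains to treat the primes. Every scale $j\ge k$ is good at $u$. By Cauchy's estimates,
\[
D_j^{(m)}\ll\ell_j^{-m}V_j^{3/4}\qquad(m=0,1,2)
\]
on the disc of radius $5\ell_j$ about $iu$. For $j>k$, the weight $\Lambda_X(p)/\log p$ equals $1$ on $B_j$. So $B_j$ contributes
\[
D_j(\delta)=D_j(iu)+O(2^{k-j}V_j^{3/4})
\]
to the main sum, and it contributes $-2\ell_kD_j'(\delta_1)\ll2^{k-j}V_j^{3/4}$ to $\Delta/\log X$. On $B_k$ the weight is $2-2\ell_k\log p$. The contributions of $B_k$ are therefore bounded combinations of $D_k$, $\ell_kD_k'$ and $\ell_k^2D_k''$. They are $O(V_k^{3/4})$, as is $D_k(iu)$. Since $\sum_{j\ge k}2^{k-j}V_j^{3/4}\ll V_k$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:contour}]
For each $u\in\cU\cap[-U,U)$, take the vertical segment
\[
\{\Re\delta=2\ell_{k(u)},\ u\le\Im\delta\le u+\ell_0\}.
\]
Join consecutive segments horizontally, and let $\Gamma$ be the resulting staircase. It has the required shape, since each $\ell_k$ is a multiple of $\ell_0$. Attach each horizontal piece to whichever of its two neighbouring vertical segments lies further to the right. Let $\Gamma_u$ be the vertical segment at $u$ together with the pieces attached to it, and write $k=k(u)$. Then $\Gamma_u$ has length at most $\ell_0+4\ell_k\le V_k\ell_0$. On $\Gamma_u$ we have $|\Im\delta-u|\le\ell_0$ and $Q^{4A\Re\delta}\le e^{8AV_k}$.

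We claim that
\begin{equation}\label{eq:onGamma}
-\log L(\tfrac12+\delta,\chi)=S_k(u)+O(V_k)\qquad(\delta\in\Gamma_u).
\end{equation}
On the vertical segment, this is Lemma~\ref{lem:local}. Consider a horizontal piece that leads to a neighbour $u'=u\pm\ell_0$, so that $k(u')<k$. Each point $\delta$ of this piece has $2\ell_j\le\Re\delta\le4\ell_j$ for some $j$ with $k(u')\le j<k$. Then $|\delta-iu'|\le5\ell_j$, and Lemma~\ref{lem:local} at $u'$ together with \eqref{eq:Pgood} gives
\[
-\log L(\tfrac12+\delta,\chi)=S_j(u')+O(V_j)=S_k(u')+O(V_k).
\]
So $\log L$ varies by $O(V_k)$ along the piece. Its right endpoint lies on the vertical segment at $u$, which proves \eqref{eq:onGamma}.

Summing over $u$, we obtain \eqref{eq:contour} with $b=8A+O(1)$.

Finally, let $\delta$ lie on one of the two half-lines, and let $u$ index the adjacent vertical segment. If $\Re\delta\le2\ell_K$, then Lemma~\ref{lem:local} applies at some level $j\ge k(u)$, and $S_j(u)\ll V_K^{3/4}$ by \eqref{eq:Pgood}. If $\Re\delta>2\ell_K$, use Lemma~\ref{lem:selberg} with $X=\sqrt{X_K}$ and estimate both sums trivially. In either case $\log L(\frac12+\delta,\chi)\ll V_K$.
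\end{proof}

\section{Polynomial majorants: proof of Proposition~\ref{prop:mean}}\label{sec:mean}

We bound $W_{z,b}(u)$ by squares of short polynomials. At each good scale we truncate an exponential, and at the scale $k(u)-1$ we insert a high power of the offending prime sum. Fix $u$, and $z$ with $|z|\le4$.

\subsection{Good scales}
Put $\lambda_j=zP_j(u)/2$ and $m_j=\lceil40V_j^{3/4}\rceil$, and let
\[
\cT_j(u)=\sum_{m=0}^{m_j}\frac{\lambda_j^m}{m!}.
\]
This polynomial involves only the primes in $B_j$, and it has length $\le X_j^{2m_j}$. If $V_0$ is large, then $\sum_j2m_j/V_j\le1/20$. So any product of distinct $\cT_j$ has length $\le Q^{1/20}$.

If scale $j$ is good at $u$, then $|\lambda_j|\le m_j/10$ by \eqref{eq:Pgood}. Hence $|e^{\lambda_j}-\cT_j|\le\sum_{m>m_j}(e/10)^m$, while $|e^{\lambda_j}|\ge e^{-m_j/10}$. It follows that
\begin{equation}\label{eq:taylor}
\exp\big(\Re\,(zP_j(u))\big)\le(1+e^{-m_j})^2|\cT_j(u)|^2 .
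\end{equation}

In the model, Lemma~\ref{lem:moments} applies to $\lambda_j$ with $\varsigma^2\le5\sum_{p\in B_j}1/p$. For large $V_0$ and $Q$, it gives $\|\lambda_j^m\|/m!\le e^{-2m}$ for all $m>m_j$. Therefore $\E|\cT_j-e^{\lambda_j}|^2\le e^{-2m_j}$. Also $\E|e^{\lambda_j}|^2\ge1$, by Jensen's inequality. Expanding the exponential one prime at a time, we obtain
\begin{equation}\label{eq:Tmean}
\E|\cT_j(u)|^2\le(1+e^{-m_j})^2\,\E|e^{\lambda_j}|^2=(1+e^{-m_j})^2\prod_{p\in B_j}\Big(1+\frac{|z|^2}{4p}+O(p^{-3/2})\Big).
\end{equation}
Note that $\prod_j(1+e^{-m_j})\ll1$.

\subsection{The bad scale}
Let $\Pi_0=1$. For $1\le k\le K$, put $\nu=V_{k-1}/20$ and
\[
\Pi_k(u)=\frac{3}{V_{k-1}^{3\nu/2}}\int_0^{2\pi}\big|D_{k-1}(iu+20\ell_{k-1}e^{i\vartheta})\big|^{2\nu}\,\frac{\d\vartheta}{2\pi}.
\]
The function $|D_{k-1}|^{2\nu}$ is subharmonic, and the Poisson kernel of a disc is at most $3$ on the concentric disc of half the radius. So $\Pi_k(u)\ge1$ whenever scale $k-1$ is not good at $u$, and in particular whenever $k(u)=k$.

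The polynomial $D_{k-1}^\nu$ has length $\le X_{k-1}^\nu=Q^{1/20}$. On the circle of integration, Lemma~\ref{lem:moments} applies with $\varsigma^2\le e^{40}$. Thus $\E\Pi_k(u)\le3(e^{40}V_{k-1}^{-1/2})^{V_{k-1}/20}$. This decays faster than exponentially in $V_k$, so for each fixed $b$,
\begin{equation}\label{eq:penalty}
e^{bV_k}\,\E\Pi_k(u)\ll e^{-V_k}\qquad(0\le k\le K).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:mean}]
By \eqref{eq:taylor},
\[
W_{z,b}(u)\one_{k(u)=k}\ll e^{bV_k}\Pi_k(u)\prod_{j=k}^K|\cT_j(u)|^2 .
\]
The right side is an average of terms $|R|^2$, with $R$ of length $\le Q^{1/10}$. By Lemma~\ref{lem:orth}, its mean under $\bE$ is at most twice its mean under $\E$. Under $\E$ the factors are independent, because they involve disjoint sets of primes. The proposition now follows from \eqref{eq:Tmean}, \eqref{eq:penalty} and Mertens' theorem.
\end{proof}

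\section{Passing to the random Euler product: proof of Proposition~\ref{prop:low}}\label{sec:low}

Throughout this section $z=2$ and $n\in\Z$ is fixed. All estimates are uniform in $n$. The saving will come from the primes up to $y$, where $\log y$ is a small power of $\log Q$. Precisely, let $J$ be the least index with $\log X_J\le(\log Q)^{1/100}$, and put
\[
y=X_J,\qquad N=\lceil(\log y)^3\rceil,\qquad\xi(u)=2\Re S_J(u).
\]
Then $J<K$, $\log y\asymp(\log Q)^{1/100}$ and $V_J\ge(\log Q)^{99/100}$. We sample $\xi$ on the set
\[
\cV=\{n,\ n+1/N,\ \dots,\ n+(N-1)/N\},
\]
and write $\bxi=(\xi(v))_{v\in\cV}\in\R^N$. Let $g=(g_v)_{v\in\cV}$ be a standard Gaussian vector, independent of $\chi$ and $\alpha$. From now on, $\bE$ and $\E$ also average over $g$.

\subsection{A transfer lemma}
The next lemma says that $\bxi+g$ has essentially its model distribution, even after we weight the family by the square of a polynomial in the large primes.

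\begin{lemma}\label{lem:transfer}
Let $R$ be a polynomial of length $\le Q^{1/10}$ that involves only primes greater than $y$. Let $\Psi$ be a measurable function supported in $[-2N,2N]^N$, with $0\le\Psi\le e^{3N}$. Then
\[
\bE\big[|R|^2\Psi(\bxi+g)\big]=\|R\|^2\big(\E\Psi(\bxi+g)+O(e^{-N})\big).
\]
\end{lemma}

\begin{proof}
We may assume that $\|R\|=1$. Put $d(\theta)=\bE[|R|^2e^{i\theta\cdot\bxi}]-\E e^{i\theta\cdot\bxi}$. Then $|d(\theta)|\le3$ for all $\theta\in\R^N$. We first show that $d(\theta)\ll e^{-N^2}$ when $|\theta|\le N$.

For such $\theta$ we have $\sum_v|\theta_v|\le N^{3/2}$. Hence $\theta\cdot\bxi=2\Re D$, where $D$ has the form in Lemma~\ref{lem:moments}, involves only primes $p\le y$, and has $\varsigma^2\ll N^3\log\log y$. Therefore $\|D^m\|\le(N^2\sqrt m)^m$ for $m\ge1$.

Let $\nu=N^5$. For $m\le2\nu$, the polynomial $RD^m$ has length $\le Q^{1/10}y^{4\nu}\le Q^{1/5}$. Also $R$ and $D$ are independent under $\E$. Expanding $(D+\overline D)^m$ and applying Lemma~\ref{lem:orth}, we get
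\[
\bE\big[|R|^2(\theta\cdot\bxi)^m\big]=\E(\theta\cdot\bxi)^m+O\big(Q^{-1/2}(2N^2\sqrt{2\nu})^m\big)\qquad(m\le2\nu).
\]
For real $\tau$ we have $|e^{i\tau}-\sum_{m<2\nu}(i\tau)^m/m!|\le\tau^{2\nu}/(2\nu)!$. It follows that
\[
d(\theta)\ll\frac{\E(\theta\cdot\bxi)^{2\nu}}{(2\nu)!}+Q^{-1/2}e^{2N^2\sqrt{2\nu}}\ll\Big(\frac{eN^2}{\sqrt\nu}\Big)^{2\nu}+Q^{-1/3}\ll e^{-N^2},
\]
where we used $N\asymp(\log Q)^{3/100}$.

By Fourier inversion, the error in the lemma equals
\[
\frac1{(2\pi)^N}\int_{\R^N}\widehat\Psi(\theta)e^{-|\theta|^2/2}d(\theta)\,\d\theta .
\]
Here $|\widehat\Psi|\le(4N)^Ne^{3N}$. The measure $(2\pi)^{-N}e^{-|\theta|^2/2}\d\theta$ has total mass at most $1$, and it gives mass at most $e^{-N^2/4}$ to $\{|\theta|>N\}$. So the error is $\ll(4N)^Ne^{3N-N^2/4}\ll e^{-N}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:low}}
We first remove two negligible contributions to $I_n$. By Proposition~\ref{prop:mean}, the points $u$ with $k(u)>J$ contribute $\ll e^{-V_J}\log Q\ll1$ to $\bE I_n$.

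Next, let $\cG$ be the event that $|\xi|+|\xi'|\le N$ on $[n,n+1]$. The supremum of $|\xi|+|\xi'|$ there is at most $\int_n^{n+1}(|\xi|+2|\xi'|+|\xi''|)\,\d u$. By Lemmas~\ref{lem:orth} and~\ref{lem:moments}, each of $\xi(u)$, $\xi'(u)$ and $\xi''(u)$ has $400$th moment $\ll(\log y)^{800}$ under $\bE$. Markov's inequality gives
\[
\bP(\cG^c)\ll(\log y)^{-400}\ll(\log Q)^{-4}.
\]
Since $W_{2,b}^2=W_{4,2b}$, Proposition~\ref{prop:mean} gives $\bE I_n^2\ll(\log Q)^4$. Thus $\bE[I_n\one_{\cG^c}]\ll1$, by Cauchy--Schwarz.

For the remaining part, we keep the small primes in exponential form and majorise only the large ones. If $k(u)\le J$, then \eqref{eq:taylor} gives
\[
W_{2,b}(u)\ll e^{\xi(u)}\cM(u),\qquad\cM(u):=\sum_{k=0}^Je^{bV_k}\Pi_k(u)\prod_{j=k}^{J-1}|\cT_j(u)|^2 .
\]
For $v\in\cV$, put $\cM_v=\ell_0\sum_{u\in\cU\cap[v,v+1/N)}\cM(u)$. This is a positive combination of terms $|R|^2$ with $R$ as in Lemma~\ref{lem:transfer}. By \eqref{eq:Tmean} and \eqref{eq:penalty},
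\begin{equation}\label{eq:Mv}
\E\cM_v\ll\frac1N\cdot\frac{\log Q}{\log y}.
\end{equation}
On $\cG$, the function $\xi$ varies by at most $1$ on each interval $[v,v+1/N)$. Therefore
\begin{equation}\label{eq:reduced}
\bE I_n^q\ll1+\bE\Big[\one_\cG\Big(\sum_{v\in\cV}e^{\xi(v)}\cM_v\Big)^q\Big].
\end{equation}

We now add the Gaussian vector. The function $\mathbf x\mapsto(\sum_ve^{x_v}\cM_v)^q$ is log-convex, and hence convex. The event $\{\max_v|g_v|\le N\}$ has probability at least $1/2$, and conditionally on it $g$ has mean zero. On the intersection of this event with $\cG$, the vector $\bxi+g$ lies in the cube $\mathcal C=[-2N,2N]^N$. By Jensen's inequality, the last term in \eqref{eq:reduced} is at most $2\Xi$, where
\[
\Xi=\bE\Big[\one_{\mathcal C}(\bxi+g)\Big(\sum_ve^{\xi(v)+g_v}\cM_v\Big)^q\Big].
\]

For $\mathbf x\in\R^N$, define
\[
Z(\mathbf x)=\frac1N\sum_ve^{x_v},\qquad
\Psi(\mathbf x)=\one_{\mathcal C}(\mathbf x)Z(\mathbf x)^q,\qquad
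\Psi_v(\mathbf x)=\one_{\mathcal C}(\mathbf x)e^{x_v}Z(\mathbf x)^{q-1}.
\]
Then $\sum_v\Psi_v=N\Psi\le Ne^{2N}$, so Lemma~\ref{lem:transfer} applies to $\Psi$ and to each $\Psi_v$. We use H\"older's inequality, then that lemma, and then \eqref{eq:Mv}:
\begin{equation}\label{eq:Xi}
\Xi\le\Big(\sum_v\bE\big[\cM_v\Psi_v(\bxi+g)\big]\Big)^q\big(\bE\Psi(\bxi+g)\big)^{1-q}
\ll\Big(\frac{\log Q}{\log y}\Big)^q\big(1+\E\Psi(\bxi+g)\big).
\end{equation}

Only the model remains. Averaging over $g$ by Jensen's inequality gives $\E\Psi(\bxi+g)\le e^{q/2}\,\E Z(\bxi)^q$. Comparing each sample of $e^\xi$ with its mean over the following interval of length $1/N$, we find
\[
Z(\bxi)\le\int_n^{n+1}e^{\xi(u)}\,\d u+\frac1N\int_n^{n+1}|\xi'(u)|e^{\xi(u)}\,\d u .
\]
We have $\E e^{2\xi(u)}\ll(\log y)^4$ and $\E\xi'(u)^2\ll(\log y)^2$, so the second term has expectation $O(1)$. Moreover,
\[
e^{\xi(u)}\asymp\prod_{p\le y}\big|1-\alpha(p)p^{-1/2-iu}\big|^2,
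\]
and the law of this process is invariant under translations in $u$. Proposition~\ref{prop:chaos} therefore gives
\[
\E\Psi(\bxi+g)\ll\Big(\frac{\log y}{1+(1-q)\sqrt{\log\log y}}\Big)^q .
\]
Insert this in \eqref{eq:Xi} and \eqref{eq:reduced}. Since $\log\log y\asymp\log\log Q$, the proposition follows. \qed

\section{Short intervals and progressions: proof of Theorem~\ref{thm:short}}\label{sec:short}

We gain on Theorem~\ref{thm:every} by discarding the integers with few prime factors. Assume, as we may, that $\ep<1/2$. Put
\[
\omega_0=\lceil(1-\ep)\log\log x\rceil,\qquad\mu^*(n)=\mu(n)\one_{\omega(n)\ge\omega_0}.
\]

Let $I\subset[0,4x]$ be an interval of length at least $\sqrt x$. Let $r$ be $1$ or a prime with $r\le|I|^{1/2}$, and let $(a,r)=1$. For $0<\rho<1$, Shiu's theorem \cite{Shiu} gives
\[
\sum_{n\in I,\ n\equiv a\,(r)}\rho^{\omega(n)}\ll\frac{|I|}{r}(\log x)^{\rho-1}.
\]
Take $\rho=1-\ep$. We have $\one_{\omega(n)<\omega_0}\le\rho^{\omega(n)-\omega_0}$ and $\ep+(1-\ep)\log(1-\ep)\ge\ep^2/2$. Hence
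\begin{equation}\label{eq:shiu}
\#\{n\in I:\ n\equiv a\,(r),\ \omega(n)<\omega_0\}\ll\frac{|I|}r(\log x)^{-\ep^2/2}.
\end{equation}
So it is enough to prove the theorem for $\mu^*$.

For a fixed $w\in C_c^\infty(0,4)$, Cauchy's formula gives
\begin{equation}\label{eq:cauchy}
M^*(\chi):=\sum_n\mu^*(n)\chi(n)w(n/x)=\frac1{2\pi i}\oint_{|z|=\sqrt2}M_z(x,\chi)\,\frac{z^{-\omega_0}}{z-1}\,\d z .
\end{equation}
If $x^{1/4}\le Q\le2x^2$, then Lemma~\ref{lem:twist} with $A=4$ shows that
\begin{equation}\label{eq:Mstar}
\bE\big[|M^*(\chi)|\one_{\chi\text{ regular}}\big]\ll2^{-\omega_0/2}\sqrt x\,(\log x)^{1/2}(\log\log x)^2\ll\sqrt x\,(\log x)^{\kappa+\ep/2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:short}\textup{(ii)}]
For $r\le x^{1/4}$, the claim follows from \eqref{eq:littlewood}. Let $r>x^{1/4}$. By approximating the sharp cutoff, it suffices to show that
\[
\sum_{n\equiv a\,(r)}\mu^*(n)w(n/x)=\bE\big[\overline{\chi(a)}M^*(\chi)\big]=o(x/r)
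\]
for each fixed $w\in C_c^\infty(0,1)$. The regular characters are covered by \eqref{eq:Mstar}.

There are two other characters, each of weight $1/(r-1)$. For the principal one, $M^*(\chi)=o(x)$ by \eqref{eq:littlewood} and \eqref{eq:shiu}. For the quadratic one, move the line in \eqref{eq:mellin} to $\Re s=0.55$. Then \eqref{eq:Fz}, \eqref{eq:lindelof} and \eqref{eq:cauchy} give $M^*(\chi)\ll x^{0.6}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:short}\textup{(i)}]
By subdividing the interval, we may assume that $h\asymp\sqrt x(\log x)^{\kappa+\ep}$. By approximating its indicator function, it suffices to show that
\[
\mathcal S:=\sum_n\mu^*(n)\psi\Big(\frac xh\log\frac nx\Big)=o(h)
\]
for each fixed $\psi\in C_c^\infty(0,1)$. Choose $w$ equal to $1$ on $[1,2]$, and write $G(t)=M^*(\chi)$ for $\chi(n)=n^{-it}$. Fourier inversion for $\psi$ gives
\begin{equation}\label{eq:S}
\mathcal S\ll\frac hx\int_\R\frac{|G(t)|}{(1+|t|h/x)^2}\,\d t .
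\end{equation}
Put $T_0=(\log x)^{\ep^2/4}$. We split the integral into four ranges.

For $|t|\le T_0$, the bounds \eqref{eq:littlewood} and \eqref{eq:shiu} give $G(t)\ll x(\log x)^{-\ep^2/2}$. This range contributes $O(h/T_0)$ to \eqref{eq:S}.

For $T_0<|t|\le x^{1/4}$, take the integral \eqref{eq:mellin} on the line $\Re s=1+1/\log x$, where $F_z\ll(\log x)^2$. Move the part $|\Im s|\le|t|/2$ to $\Re s=0.55$. The rectangle crossed stays away from the pole of $\zeta(s+it)$, and $F_z\ll|t|^{1/10}$ on it by \eqref{eq:Fz} and \eqref{eq:lindelof}. By \eqref{eq:cauchy} and the decay of $\tilde w$, for any fixed $B$ we get
\[
G(t)\ll x^{0.6}+x(\log x)^2|t|^{-B}.
\]
If $B$ is large in terms of $\ep$, the last term is $O(x/t^2)$. This range contributes $O(hx^{-0.15}+h/T_0)$.

For $x^{1/4}<|t|\le x^2$, decompose into dyadic pieces $T/2<|t|\le T$. Such $t$ are regular for the family (Z) of conductor $T$, so \eqref{eq:Mstar} gives
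\[
\int_{T/2<|t|\le T}|G(t)|\,\d t\ll T\sqrt x(\log x)^{\kappa+\ep/2}.
\]
The sum of $(Th/x)(1+Th/x)^{-2}$ over dyadic $T$ is bounded. So this range contributes $O(\sqrt x(\log x)^{\kappa+\ep/2})=o(h)$.

For $|t|>x^2$, the trivial bound $G(t)\ll x$ gives a contribution $O(1)$. Altogether, $\mathcal S=o(h)$.
\end{proof}

\appendix
\section{Low moments of critical chaos: proof of Proposition~\ref{prop:chaos}}\label{sec:app}

Write $\beta_p(u)=\alpha(p)p^{-1/2-iu}$, and put
\[
F(u)=\prod_{p\le y}|1+\beta_p(u)|^{-2},\qquad Z_0=\int_0^1F(u)\,\d u .
\]
Harper proved that, uniformly for large $y$ and $2/3\le q\le1$,
\begin{equation}\label{eq:harperchaos}
\E Z_0^q\ll\Big(\frac{\log y}{1+(1-q)\sqrt{\log\log y}}\Big)^q .
\end{equation}
See \cite[Section~4]{Harper20}, or Multiplicative Chaos Result~1 in \cite{Harper23}. It is stated there for the factors $|1-\beta_p|^{-2}$ and the interval $[-1/2,1/2]$. The two forms are equivalent, because rotating the $\alpha(p)$ does not change their law.

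The integrand in Proposition~\ref{prop:chaos} equals $F(u)H(u)$, where $H(u)=\prod_{p\le y}|1-\beta_p(u)^2|^2$. We must remove $H$ without losing the uniformity in $q$. By H\"older's inequality,
\begin{equation}\label{eq:appholder}
\E\Big(\int_0^1F(u)H(u)\,\d u\Big)^q\le\Big(\int_0^1\E\big[Z_0^{q-1}F(u)H(u)\big]\,\d u\Big)^q\big(\E Z_0^q\big)^{1-q}.
\end{equation}
Fix $u$, and let $\widetilde\E$ denote expectation under the probability measure with density proportional to $Z_0^{q-1}F(u)$. Changing a single variable $\alpha(p)$ changes $\log F$ by $O(p^{-1/2})$, uniformly on $[0,1]$. So it changes the logarithm of the density by $O(p^{-1/2})$, uniformly in $q$. This property survives integrating out the primes greater than $p$.

Under $\widetilde\E$, the conditional law of $\alpha(p)$ given the smaller primes therefore has density $1+O(p^{-1/2})$ with respect to the uniform measure. Hence
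\[
\widetilde\E\Big[\,|1-\beta_p(u)^2|^2\ \Big|\ \alpha(p'),\ p'<p\Big]=1+O(p^{-3/2}).
\]
Conditioning successively, we obtain $\widetilde\E H(u)\ll1$, that is,
\[
\E\big[Z_0^{q-1}F(u)H(u)\big]\ll\E\big[Z_0^{q-1}F(u)\big].
\]
After integration over $u$, the right side of \eqref{eq:appholder} is $\ll\E Z_0^q$. The proposition now follows from \eqref{eq:harperchaos}. \qed

\end{document}
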